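\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\spn}{span}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cn}{\mathcal{C}_n}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Learning the Intersection of Two Halfspaces]
{Cube-Root Bounds for Learning the\\ Intersection of Two Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The intersection of two halfspaces on $\{0,1\}^n$ can have threshold
degree $\Omega(n)$, and the best known algorithm for learning it takes
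time $2^{\tilde O(\sqrt n)}$. We lower the exponent from $1/2$ to $1/3$
in two senses. The class can be learned under an arbitrary unknown
distribution with $2^{\tilde O(n^{1/3})}$ statistical queries of
tolerance $2^{-\tilde O(n^{1/3})}$. It can also be learned under any
fixed distribution in time $2^{\tilde O(n^{1/3})}$, given advice that
depends on the distribution but not on the target. With no advice, we
give a distribution-free algorithm that runs in time
$n^{O(\sqrt{\log W\log n}+\log n)}$ when one of the two halfspaces has
weight at most $W$. In particular, the intersection of a majority function
with an arbitrary halfspace is PAC learnable in time $n^{O(\log n)}$.
The proofs use Farey fractions and a lattice potential.
\end{abstract}

\section{Introduction}

A single halfspace is PAC learnable~\cite{Val} in polynomial time by
linear programming. Whether the same is true of the intersection of two
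halfspaces is one of the oldest questions in learning theory. The standard
approach is to write the target as the sign of a polynomial of degree $d$,
which gives an algorithm with running time $n^{O(d)}$. The least such $d$
is called the \emph{threshold degree}. Klivans, O'Donnell, and
Servedio~\cite{KOS} used this approach, with the rational approximants of
Newman~\cite{New} and Beigel, Reingold, and Spielman~\cite{BRS}, to learn
two halfspaces of weight $W$ in time $n^{O(\log W)}$.
Sherstov~\cite{She1,She2} then showed that it fails for large weights. The
intersection of two halfspaces on $\{0,1\}^n$ can have threshold degree
$\Omega(n)$. Even when one of the two is the majority function, the degree
can be $\Omega(\sqrt{n\log n})$.

The first subexponential algorithm was found recently by Alman, Patel, and
Servedio~\cite{APS}. It runs in time $2^{\tilde O(\sqrt n)}$, works over
$\mathbb R^n$, and extends to any function of a constant number of
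halfspaces. Patel and Vempala~\cite{PV} reached the same exponent for
intersections of polynomially many halfspaces with an inverse-polynomial
margin.

Unconditional evidence of hardness for such problems comes mainly from
Kearns's \emph{statistical query} model~\cite{Kea}. In that model,
$\sqrt n$ halfspaces require $2^{\Omega(\sqrt n)}$ queries~\cite{KS07},
and there are superpolynomial lower bounds for slowly growing numbers of
halfspaces~\cite{Tie}. For two halfspaces, no superpolynomial lower bound
is known, and we know of no upper bound better than
$2^{\tilde O(\sqrt n)}$. Bun and Juvekar~\cite{BJ} proved that every fixed
feature map that makes the class linearly separable on $\{0,1\}^n$ has
dimension $2^{\Omega(\sqrt n)}$. It is thus natural to ask whether
$\sqrt n$ is the true exponent.

\subsection*{Our Results}

We show that it is not the true exponent for statistical queries, nor for
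learning under any one distribution. Table~\ref{tab} compares our bounds
with earlier ones. Let $\Cn$ be the class of all Boolean functions of two
halfspaces on $\{0,1\}^n$, and let $0<\eps<1/2$.

\begin{table}[b]
\centering
\begin{tabular}{lll}
\textit{Setting} & \textit{Bound} & \textit{Reference}\\ \hline
any weights & time $2^{\tilde O(\sqrt n)}$ & \cite{APS}\\
any weights & $2^{\tilde O(n^{1/3})}$ statistical queries & Theorem~\ref{thm:sq}\\
any weights, fixed distribution & time $2^{\tilde O(n^{1/3})}$, with advice & Theorem~\ref{thm:advice}\\
both weights at most $W$ & time $n^{O(\log W)}$ & \cite{KOS}\\
one weight at most $W$ & time $n^{O(\sqrt{\log W\log n}+\log n)}$ & Theorem~\ref{thm:weight}
\end{tabular}
\medskip
\caption{Learning two halfspaces on $\{0,1\}^n$ to constant error.}
\label{tab}
\end{table}

\begin{maintheorem}[Main result]\label{thm:sq}
The class $\Cn$ can be learned to error $\eps$, under an arbitrary unknown
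distribution, with at most $T$ statistical queries of tolerance at least
$1/T$, where
\[
T=2^{O(n^{1/3}\log^{4/3}n)}\cdot\poly(1/\eps).
\]
\end{maintheorem}

Together with~\cite{BJ}, this shows that the statistical query complexity
of two halfspaces is superpolynomially smaller than their dimension
complexity. The first separation of these two measures, for a subclass of
DNF formulas, is due to Patel~\cite{Pat}.

Theorem~\ref{thm:sq} places no limit on computation. Its expensive step
concerns the distribution of the examples alone and can be done in advance.

\begin{maintheorem}\label{thm:advice}
There is an algorithm with the following property. For every distribution
$D$ on $\{0,1\}^n$ and every $\eps$, there is an advice string with which
the algorithm learns every $f\in\Cn$ to error $\eps$ from random examples
drawn from $D$. The running time and the length of the advice are at most
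\[
2^{O((n\log(1/\eps))^{1/3}\log^{4/3}n)}\cdot\poly(1/\eps).
\]
\end{maintheorem}

Thus no distribution of examples that is independent of the target can
witness hardness beyond $2^{\tilde O(n^{1/3})}$ against nonuniform
algorithms. When one halfspace has bounded weight, the advice is
unnecessary.

\begin{maintheorem}\label{thm:weight}
Let $W\geq2$. The functions in $\Cn$ in which one halfspace has weight at
most $W$, the other being arbitrary, are PAC learnable under arbitrary
distributions in time
\[
n^{O(\sqrt{\log W\log n}\,+\,\log n)}\cdot\poly(1/\eps).
\]
\end{maintheorem}

For the intersection of a halfspace and a majority function, this replaces
$2^{\tilde O(\sqrt n)}$ by $n^{O(\log n)}$. For $W=2^{n^c}$ with $0<c<1$,
the running time is $2^{\tilde O(n^{c/2})}$. This improves on
both~\cite{KOS} and~\cite{APS}, even though the threshold degree can be
$\Omega(n^c)$ for such weights~\cite{She2}.

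We do not settle whether $\Cn$ is learnable in polynomial time. Nor do we
improve the running time of~\cite{APS} when the distribution is unknown and
both weights are unrestricted. Unlike~\cite{APS}, our results concern the
Boolean cube only.

\subsection*{Our Techniques}

As in~\cite{APS}, we normalize the data, find a weak hypothesis on part of
the domain, and boost. That paper looks for a region on which a halfspace
is nearly constant. We ask for much less. Let $p,q$ be the two affine
functions that define the target. We want a set $A$ containing a
\emph{single} point at which $|p|$ and $|q|$ are both within a factor
$2^L$ of their maxima on $A$.

Given such a point, rational approximation applied to $p$ and $q$ would
cost degree about $L$. Our first idea is to change variables. If
$ab'-a'b=1$, then the signs of $p^aq^b$ and $p^{a'}q^{b'}$ determine the
signs of $p$ and $q$. There are about $k^2$ consecutive pairs of Farey
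fractions $b/a<b'/a'$ with denominators up to $k$. For one of these pairs,
the two monomials come within a factor $2^{O(L/k^3)}$ of their maxima at a
common point. Take $k\approx L^{1/4}$ and remove outliers, in the sense
of~\cite{BFKV,DV}. The polynomial of~\cite{BRS} in the new variables then
has degree $\tilde O(\sqrt L)$ and correlates with the target.

Our second idea produces the point. If there is none, then two very thin
slabs cover $A$. We attach to each subset of the cube a lattice index
between $1$ and $2^{O(n\log n)}$, which cannot increase when we pass to a
subset. While some slab holds a constant fraction of the probability and
lowers the index by a factor $2^L$, we move into it. This happens at most
$\tilde O(n/L)$ times. Afterwards, the points in any heavy thin slab lie on
the zero set of an affine function $z$ that takes integer values of size at
most $2^L$. The polynomials $z^2p$ and $z^2q$ then have the desired point.

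The total exponent is $\tilde O(n/L+\sqrt L)$, which is
$\tilde O(n^{1/3})$ for $L\approx n^{2/3}$. A balance of the same shape
appears in the DNF algorithm of Klivans and Servedio~\cite{KS04}.

\section{Preliminaries}

\subsection*{Notation.}
Let $X=\{0,1\}^n$ with $n\geq2$. Boolean functions take values $\pm1$, we
put $\sign 0=1$, and $\log$ has base $2$. For $A\subseteq X$, we write
$\one_A$ for the indicator of $A$ and $\|F\|_A=\max_{x\in A}|F(x)|$. If
$\nu(A)>0$, then $\nu|A$ is the distribution $\nu$ conditioned on $A$.
The number of multilinear monomials of degree at most $d\geq1$ is denoted
$N_d$, so that $n+1\leq N_d\leq(n+1)^d$.

\subsection*{Halfspaces and slabs.}
A \emph{halfspace} is a function $\sign p$, where $p$ is affine and has no
zeros on $X$. It has \emph{weight} at most $W$ if $p$ can be chosen with
integer coefficients whose absolute values sum to at most $W$. In that
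case $1\leq|p|\leq W$ on $X$. Every halfspace has weight
$2^{O(n\log n)}$~\cite{Mur}, and majority has weight $O(n)$. The members
of $\Cn$ are the functions $\Phi(\sign p,\sign q)$ with
$\Phi\colon\{-1,1\}^2\to\{-1,1\}$ arbitrary.

A \emph{slab} is a set $\{x\in X:|\ell(x)|\leq1\}$ with $\ell$ affine. By
the Sauer--Shelah lemma, there are at most $2^{(n+1)N_d}$ sets of the form
$\{x\in X:F(x)\geq0\}$ with $\deg F\leq d$.

\subsection*{Statistical queries and boosting.}
A \emph{statistical query} to $(D,f)$ with tolerance $\tau$ is a function
$\psi\colon X\times\{-1,1\}\to[-1,1]$. The answer may be any number within
$\tau$ of $\E_D[\psi(x,f(x))]$. Learners that use random examples are
required to succeed with probability $2/3$, which can be amplified in the
usual way.

Boosting with statistical queries is due to Aslam and Decatur~\cite{AD}.
We use the following standard form of it; see~\cite{TTV,Fel12}.

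\begin{lemma}[Boosting]\label{lem:boost}
Suppose a procedure, run on any distribution $\nu\leq(4/\eps)D$, returns a
Boolean function $h$ with $\E_\nu[fh]\geq\gamma$. Then at most
$4/(\gamma\eps)^2$ calls give a hypothesis with error at most $\eps$ under
$D$. This hypothesis is determined by $\gamma$, $\eps$, and the list of
functions returned. If the procedure makes only statistical queries of
tolerance $\tau$ to $(\nu,f)$, then the whole process needs only queries of
tolerance $\Omega(\eps\tau)$ to $(D,f)$: two for each of the procedure's
queries, and one more per round.
\end{lemma}

\begin{proof}
Maintain $g\colon X\to[-1,1]$, initially $0$, and put $\omega=1-fg$, so
that $0\leq\omega\leq2$ and $f-g=\omega f$. Estimate $\E_D[\omega]$ to
within $\eps/4$. If the estimate is at most $3\eps/4$, output $\sign g$.
Its error is at most $\E_D[\omega]\leq\eps$.

Otherwise $\E_D[\omega]\geq\eps/2$, and we may run the procedure on
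$\nu=\omega D/\E_D[\omega]$. With $t=\gamma\eps/2$, it returns $h$ such
that $\E_D[(f-g)h]\geq t$. Replace $g$ by $g+th$, truncated to $[-1,1]$.
This lowers $\E_D[(f-g)^2]$, which starts at $1$, by at least $t^2$.
Queries are simulated through the identity
$\E_\nu[\psi]=\E_D[\omega\psi]/\E_D[\omega]$.
\end{proof}

\begin{lemma}[Rounding]\label{lem:round}
Let $\|F\|_A\leq1$ and $\E_\nu[fF\one_A]\geq\beta>0$. Put
$m=\lceil4/\beta\rceil$. Consider the $2m$ hypotheses that equal
$\sign(F+1-2j/m)$ on $A$, for some $j\in\{1,\dots,m\}$, and equal a
constant $\pm1$ outside $A$. One of them satisfies
$\E_\nu[fh]\geq\beta/2$.
\end{lemma}

\begin{proof}
Their average is within $2/m$ of $F\one_A$ at every point.
\end{proof}

\section{From a Common Margin to a Correlated Polynomial}

This section shows that one well-placed point, together with the absence of
outliers, makes the target correlate with a polynomial of low degree. The
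two hypotheses are as follows.

\begin{definition}
Let $A\subseteq X$ and $L\geq1$. A Boolean function $f$ is
\emph{$L$-balanced on $A$} if there are polynomials $P,Q$ of degree at most
$3$, a function $\Phi$, and a point $x_0\in A$ such that
\[
|P(x_0)|\geq2^{-L}\|P\|_A>0,\qquad |Q(x_0)|\geq2^{-L}\|Q\|_A>0,
\]
and $f=\Phi(\sign P,\sign Q)$ at every point of $A$ where $PQ\neq0$.
\end{definition}

\begin{definition}
A distribution $\nu$ supported in $A$ is \emph{$(d,K)$-regular on $A$} if
$\E_\nu[F^2]\geq\|F\|_A^2/K$ for every polynomial $F$ of degree at most $d$.
\end{definition}

We begin with the change of variables. The counting in its proof is of a
kind that goes back to Jarn\'{\i}k's work on convex curves~\cite{Jar}.

\begin{lemma}\label{lem:farey}
Let $f$ be $L$-balanced on $A$, and let $k\geq2$ be an integer. Then there
are polynomials $G,H$ of degree at most $6k$ and a function $\Psi$ such that
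\[
\|G\|_A=\|H\|_A=1,\qquad \|GH\|_A\geq2^{-24L/k^3},
\]
and $f=\Psi(\sign G,\sign H)$ at every point of $A$ where $GH\neq0$.
\end{lemma}

\begin{proof}
List in increasing order the reduced fractions $b/a\in[1/2,1]$ with
$a\leq k$. Consecutive fractions $b/a<b'/a'$ satisfy~\cite[Ch.~III]{HW}
\begin{equation}\label{eq:farey}
ab'-a'b=1,\qquad a+a'>k.
\end{equation}
By symmetry about $1/2$, the number of consecutive pairs is
$\frac12\sum_{a\leq k}\varphi(a)$, where $\varphi$ is Euler's function.
The square $\{1,\dots,k\}^2$ contains $2\sum_{a\leq k}\varphi(a)-1$ coprime
pairs. This number is at least $k^2/2$, because the reciprocal squares of
the primes sum to less than $1/2$. So there are at least $k^2/8$
consecutive pairs.

On the points of $A$ where $PQ\neq0$, put
\[
u=\log(|P|/\|P\|_A),\qquad v=\log(|Q|/\|Q\|_A).
\]
Both functions are nonpositive, and both are at least $-L$ at $x_0$. For
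each fraction $b/a$, fix a point that maximizes $au+bv$. At this point
$bv\geq au+bv\geq-(a+b)L$. Since $a\leq2b$, we get
\begin{equation}\label{eq:range}
-3L\leq v\leq0.
\end{equation}

Let $x,x'$ be the points fixed for consecutive fractions $b/a<b'/a'$. The
quantities
\begin{align*}
s&=(au+bv)(x)-(au+bv)(x'),\\
s'&=(a'u+b'v)(x')-(a'u+b'v)(x)
\end{align*}
are nonnegative. By~\eqref{eq:farey},
\[
a's+as'=(ab'-a'b)\,(v(x')-v(x))=v(x')-v(x).
\]
Summed over all consecutive pairs, the right side telescopes, and
by~\eqref{eq:range} the total is at most $3L$. Hence some pair has
$a's+as'\leq24L/k^2$. As $a+a'>k$, this pair has
$\min\{s,s'\}\leq24L/k^3$.

Let $G$ and $H$ be $P^aQ^b$ and $P^{a'}Q^{b'}$, each divided by its norm on
$A$. Their degrees are at most $6k$. We have $|GH|(x')=2^{-s}$ and
$|GH|(x)=2^{-s'}$, which gives the bound on $\|GH\|_A$. Finally, $GH\neq0$
exactly when $PQ\neq0$. At such points, since $ab'+a'b$ is odd,
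\[
\sign P=(\sign G)^{b'}(\sign H)^{b},\qquad
\sign Q=(\sign G)^{a'}(\sign H)^{a}.\qedhere
\]
\end{proof}

The next lemma uses the polynomial of Newman~\cite{New} in the manner of
Beigel et al.~\cite{BRS}. Here $G$ and $H$ may be arbitrarily small at some
points. We check that these points contribute little.

\begin{lemma}\label{lem:newman}
Let $\|G\|_A,\|H\|_A\leq1$, and let $f=\Psi(\sign G,\sign H)$ at every
point of $A$ where $GH\neq0$. Let $\nu$ be a distribution on $A$ with
$\E_\nu[(GH)^2]\geq4^{-w}$, where $w\geq1$ is an integer. Then there is a
polynomial $F$ of degree at most $(4w+10)(\deg G+\deg H)$ with
\[
\|F\|_A\leq1,\qquad \E_\nu[fF]\geq2^{-2w(2w+5)-16}.
\]
\end{lemma}

\begin{proof}
Put $m=2w+4$ and $S(t)=\prod_{i=0}^m(t+2^{-i})^2$. For $0\leq t\leq1$,
\begin{align}
&0\leq S(-t)\leq S(t),\qquad t^{2m+2}\leq S(t)\leq e^4,\label{eq:S1}\\
&S(-t)\leq S(t)/9\quad\text{if }t\geq2^{-m},\label{eq:S2}\\
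&S(t)\leq2^{-(m-2)(m+1)}\quad\text{if }t\leq2^{-m}.\label{eq:S3}
\end{align}
For~\eqref{eq:S2}, consider the factor with $2^{-i}\leq t\leq2^{1-i}$.
For~\eqref{eq:S3}, bound the $i$th factor by $(2^{1-i})^2$. Define
\[
F_0=\sum_{\sigma,\tau\in\{-1,1\}}\Psi(\sigma,\tau)\,S(\sigma G)\,S(\tau H).
\]
By~\eqref{eq:S1}, we have $|F_0|\leq4S(|G|)S(|H|)\leq4e^8<2^{14}$ on $A$.

At a point where $\min\{|G|,|H|\}\geq2^{-m}$, the term with
$\sigma=\sign G$ and $\tau=\sign H$ dominates. Indeed,
by~\eqref{eq:S2},
\[
fF_0\geq\Bigl(1-\frac29-\frac1{81}\Bigr)S(|G|)S(|H|)\geq\frac12(GH)^{2m+2}.
\]
At any other point of $A$, \eqref{eq:S1} and~\eqref{eq:S3} give
\[
(GH)^{2m+2}\leq S(|G|)S(|H|)\leq e^4\,2^{-(m-2)(m+1)}.
\]
Since $4.5e^4<2^8$, it follows that everywhere on $A$,
\[
fF_0\geq\frac12(GH)^{2m+2}-2^{8-(m-2)(m+1)}.
\]
Jensen's inequality gives $\E_\nu[(GH)^{2m+2}]\geq2^{-2w(m+1)}$. Also,
$(m-2)(m+1)\geq2w(m+1)+10$. Therefore $\E_\nu[fF_0]\geq2^{-2w(m+1)-2}$,
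and we take $F=2^{-14}F_0$.
\end{proof}

Combining the two lemmas gives the result of this section. For $L\geq1$,
write
\[
\Delta(L)=\sqrt{L\log n}+\log n.
\]

\begin{theorem}[Correlation theorem]\label{thm:corr}
For every $L\geq1$ there are integers $d\leq J=O(\Delta(L))$ and a number
$\gamma=n^{-O(\Delta(L))}$, depending only on $n$ and $L$, with the
following property. If $f$ is $L$-balanced on $A$, and $\nu$ is
$(d,32N_d^4)$-regular on $A$, then some polynomial $F$ of degree at most
$J$ satisfies
\[
\|F\|_A\leq1,\qquad\E_\nu[fF]\geq\gamma.
\]
\end{theorem}

\begin{proof}
Put $k=1+\lceil(L/\log n)^{1/4}\rceil$ and $d=12k$. Take $G,H$ from
Lemma~\ref{lem:farey}. As $\deg GH\leq d$, regularity gives
$\E_\nu[(GH)^2]\geq4^{-w}$ for
\[
w=\Bigl\lceil\frac{24L}{k^3}+\frac12\log(32N_d^4)\Bigr\rceil=O(k\log n).
\]
Here we used $L\leq k^4\log n$. Lemma~\ref{lem:newman} now gives a
polynomial of degree $O(kw)=O(k^2\log n)$ with correlation
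$2^{-O(w^2)}=n^{-O(k^2\log n)}$. It remains to note that
$k^2\log n=O(\Delta(L))$.
\end{proof}

\section{A Lattice Potential and Outlier Removal}

We now arrange for the hypotheses of Theorem~\ref{thm:corr} to hold. The
same potential function serves for both. This section introduces it and
deals with regularity.

Let $v_d(x)\in\{0,1\}^{N_d}$ list the values at $x$ of the multilinear
monomials of degree at most $d$. Polynomials of degree at most $d$ on $X$
are then linear functions of $v_d(x)$. For nonempty $A\subseteq X$,
consider the lattice
\[
\Lambda(A)=\Z^{N_d}\cap\spn v_d(A).
\]
A basis of $\spn v_d(A)$ chosen from $v_d(A)$ generates a sublattice of
finite index in $\Lambda(A)$. Define $\delta_d(A)$ to be the largest such
index, and put $\delta_d(\varnothing)=0$.

\begin{lemma}\label{lem:index}
Let $\varnothing\neq R\subseteq A\subseteq X$, $N=N_d$, and
$\rho=\delta_d(A)/\delta_d(R)$.
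\begin{enumerate}
\item[(i)] $1\leq\delta_d(R)\leq\delta_d(A)\leq N^{N/2}$.
\item[(ii)] There are points $b_1,\dots,b_m\in R$, with $m\leq N$, and
polynomials $\phi_1,\dots,\phi_m$ of degree at most $d$ with the following
property. If $y\in A$ and $v_d(y)\in\spn v_d(R)$, then
$|\phi_i(y)|\leq\rho$ for all $i$, and $F(y)=\sum_iF(b_i)\phi_i(y)$ for
every $F$ of degree at most $d$.
\item[(iii)] If $y\in A$ and $v_d(y)\notin\spn v_d(R)$, then some
polynomial $z$ of degree at most $d$ vanishes on $R$, is nonzero at $y$,
and takes on $A$ only integer values of absolute value at most $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify each point $x$ with $v_d(x)$. The index of a basis is the volume
of its parallelepiped divided by the covolume of $\Lambda(A)$. The volume
is at most $N^{N/2}$ by Hadamard's inequality. The covolume is at least
$1$, being the square root of an integer Gram determinant. This gives the
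outer bounds in (i).

Since $\Lambda(R)=\Lambda(A)\cap\spn R$, a $\Z$-basis of $\Lambda(R)$
extends to a $\Z$-basis of $\Lambda(A)$. Compute all determinants in the
resulting coordinates. Then any $\dim\spn A$ points of $A$ have determinant
at most $\delta_d(A)$ in absolute value. Let $b_1,\dots,b_m\in R$ be a
basis that attains $\delta_d(R)$. Extend it by points
$c_1,\dots,c_s\in A$ to a basis of $\spn A$. The coordinate matrix is block
triangular, and therefore
\begin{equation}\label{eq:block}
\det(b_1,\dots,b_m,c_1,\dots,c_s)\in\delta_d(R)\,\Z.
\end{equation}
This determinant is nonzero, which completes (i). Note
that~\eqref{eq:block} holds for arbitrary $c_1,\dots,c_s\in A$.

For (ii), let $\phi_1,\dots,\phi_m$ be linear functions dual to
$b_1,\dots,b_m$, so that $y=\sum_i\phi_i(y)b_i$ on $\spn R$. Replacing
$b_i$ by $y$ multiplies the determinant in~\eqref{eq:block} by
$\phi_i(y)$. Hence $|\phi_i(y)|\,\delta_d(R)\leq\delta_d(A)$.

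For (iii), choose the extension with $c_s=y$, and put
\[
z(x)=\frac{\det(b_1,\dots,b_m,c_1,\dots,c_{s-1},x)}{\delta_d(R)}.
\]
This is a linear function on $\spn A$, and we extend it linearly to
$\mathbb R^N$. It vanishes on $R$ but not at $y$. On $A$, it is bounded by
$\rho$, and it is integral by~\eqref{eq:block}.
\end{proof}

The next theorem is a version of the outlier removal lemma of Blum et
al.~\cite{BFKV} and Dunagan and Vempala~\cite{DV}. We prove the form that
we need.

\begin{theorem}[Outlier removal]\label{thm:outlier}
Let $\nu$ be a distribution on $X$, let $\nu(C)>0$, and put $N=N_d$. There
are at most $N^2$ polynomials $F_j$ of degree at most $d$ such that the set
\[
A=\{x\in C:|F_j(x)|\leq1\text{ for all }j\}
\]
has $\nu(A)\geq\nu(C)/2$, and $\nu|A$ is $(d,8N^4)$-regular on $A$. Given
a list of the points of $C$ and their rational probabilities, the $F_j$ can
be found in time polynomial in $N$ and the input length.
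\end{theorem}

\begin{proof}
Start with $A=C$. If some $F$ violates regularity, scale it so that
$\|F\|_A=2N$. Then $\E_{\nu|A}[F^2]<1/(2N^2)$. By Markov's inequality, the
set $R=\{x\in A:|F(x)|\leq1\}$ keeps all but a $1/(2N^2)$ fraction of the
probability of $A$. Replace $A$ by $R$ and repeat.

To count the steps, let $y\in A$ have $|F(y)|=2N$. If
$v_d(y)\notin\spn v_d(R)$, the dimension of the span drops. Otherwise
Lemma~\ref{lem:index}(ii) gives $2N\leq N\delta_d(A)/\delta_d(R)$, so
$\delta_d$ is at least halved. Neither quantity ever increases. There are
therefore at most $N+\frac N2\log N\leq N^2$ steps, and at most half of
the probability is lost.

To find a violating $F$, minimize $\E_{\nu|A}[F^2]$ subject to $F(y)=1$,
separately for each $y\in A$. These least-squares problems can be solved
exactly by linear algebra.
\end{proof}

\section{Forcing a Common Margin}

It remains to find a large set on which the target is balanced. The set
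must work for all of $\Cn$ at once, since the learner does not know the
target. In this section, $\delta$ stands for $\delta_1$.

\begin{definition}
A set $C$ with $\mu(C)>0$ is \emph{$(L,\eta)$-stable for $\mu$} if every
slab $\Sigma$ with $\mu(C\cap\Sigma)\geq\eta\mu(C)$ satisfies
$\delta(C\cap\Sigma)\geq2^{-L}\delta(C)$.
\end{definition}

\begin{lemma}\label{lem:stable}
Let $L\geq1$, $0<\eta<1$, and $r=\lfloor(n+1)\log(n+1)/(2L)\rfloor$. Every
set $Y$ with $\mu(Y)>0$ contains an $(L,\eta)$-stable set $C$ with
$\mu(C)\geq\eta^r\mu(Y)$. Moreover, $C$ is the intersection of $Y$ with at
most $r$ slabs.
\end{lemma}

\begin{proof}
Start with $C=Y$. While some slab violates stability, intersect $C$ with
it. Each step keeps at least an $\eta$ fraction of the probability and
divides $\delta(C)$ by more than $2^L$. By Lemma~\ref{lem:index}(i), there
are at most $r$ steps.
\end{proof}

The purpose of stability is to supply the hypothesis of the next theorem.

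\begin{theorem}[Common margin]\label{thm:margin}
Let $L\geq1$ and $\varnothing\neq A\subseteq C\subseteq X$. Suppose that
whenever two slabs cover $A$, one of them, say $\Sigma$, satisfies
$\delta(C\cap\Sigma)\geq2^{-L}\delta(C)$. Then every $f\in\Cn$ is
$L'$-balanced on $A$, where
\[
L'=3L+\log(2n+2).
\]
\end{theorem}

\begin{proof}
Write $f=\Phi(\sign p,\sign q)$ and put $\kappa=2^{-L}/(2n+2)$. Consider
the slabs
\[
\Sigma_p=\{x:|p(x)|\leq\kappa\|p\|_A\},\qquad
\Sigma_q=\{x:|q(x)|\leq\kappa\|q\|_A\}.
\]
If some $x_0\in A$ lies in neither, we may take $P=p$ and $Q=q$.

Otherwise the two slabs cover $A$. By symmetry, assume that
$R=C\cap\Sigma_p$ has $\delta(C)/\delta(R)\leq2^L$. Choose $y\in A$ with
$|p(y)|=\|p\|_A$. If $v_1(y)$ were in $\spn v_1(R)$, then
Lemma~\ref{lem:index}(ii), applied to $R\subseteq C$, would give
\[
|p(y)|\leq(n+1)\,2^L\kappa\|p\|_A=\tfrac12\|p\|_A,
\]
which is false. So Lemma~\ref{lem:index}(iii) provides an affine function
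$z$ that vanishes on $R$, is nonzero at $y$, and takes integer values in
$[-2^L,2^L]$ on $C$.

Put $P=z^2p$ and $Q=z^2q$. These have degree at most $3$, and
$f=\Phi(\sign P,\sign Q)$ wherever $PQ\neq0$. Let $x_0$ maximize $|Q|$ on
$A$. Since $Q(y)\neq0$, we have $z(x_0)\neq0$. Thus $|z(x_0)|\geq1$ and
$x_0\notin\Sigma_p$. It follows that
\[
|P(x_0)|>\kappa\|p\|_A\geq\kappa\,4^{-L}\|P\|_A=2^{-L'}\|P\|_A.\qedhere
\]
\end{proof}

\section{Main Result and Generalizations}

We now turn the preceding results into learning algorithms.

A statistical query learner cannot test stability directly, because there
are exponentially many slabs. It does not need to. Being balanced on $A$ is
a property of $f$ and the set $A$, with no reference to a distribution. The
learner can therefore choose $A$ using a model of the distribution, and
check only regularity against the true one. When the check fails, it
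improves the model by multiplicative weights, as in Feldman~\cite{Fel17}.

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
By Lemma~\ref{lem:boost}, it suffices to give a weak learner for an
arbitrary unknown distribution $\nu$. Put
$L=\lceil n^{2/3}/\log^{1/3}n\rceil$. Take $r$ from
Lemma~\ref{lem:stable} and $L'$ from Theorem~\ref{thm:margin}. Take
$d,J,\gamma$ from Theorem~\ref{thm:corr} with parameter $L'$. Set
\[
N=N_d,\qquad\alpha=\frac{4^{-r}}2,\qquad
\tau=\frac{\alpha}{48N^6},\qquad\beta=\frac{\alpha\gamma}{2N_J}.
\]
Both $r$ and $\Delta(L')\log n$ are $O(n^{1/3}\log^{4/3}n)$. Hence $N_J$,
$1/\tau$, and $1/\beta$ are at most $2^{O(n^{1/3}\log^{4/3}n)}$. The
learner maintains a distribution $U$ on $X$, initially uniform, and
proceeds as follows.

\smallskip\noindent\emph{Step 1: choose a set.}
By Lemma~\ref{lem:stable}, take a set $C$ that is $(L,1/4)$-stable for $U$
and has $U(C)\geq4^{-r}$. By Theorem~\ref{thm:outlier}, take
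$A\subseteq C$ such that $U(A)\geq U(C)/2\geq\alpha$ and $U|A$ is
$(d,8N^4)$-regular on $A$. If two slabs cover $A$, one of them contains at
least a quarter of the $U$-probability of $C$. By stability and
Theorem~\ref{thm:margin}, the target $f$ is $L'$-balanced on $A$. This step
makes no queries.

\smallskip\noindent\emph{Step 2: test the model.}
Lemma~\ref{lem:index}(ii) with $R=A$ gives at most $N$ polynomials
$\phi_i$ with $\|\phi_i\|_A\leq1$. On $A$, every $F$ of degree at most $d$
equals $\sum_ic_i\phi_i$ with $|c_i|\leq\|F\|_A$. Query the functions
$\one_A$ and $\phi_i\phi_j\one_A$ with tolerance $\tau$.

Suppose some answer differs from the corresponding expectation under $U$ by
more than $2\tau$. Then the learner knows a function
$\psi\colon X\to[-1,1]$ with $\E_\nu[\psi]-\E_U[\psi]\geq\tau$. It replaces
$U$ by $Ue^{\tau\psi}/\E_U[e^{\tau\psi}]$ and returns to Step~1. By
Hoeffding's lemma, the relative entropy $\mathrm{KL}(\nu\,\|\,U)$ changes by
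\[
\ln\E_U[e^{\tau\psi}]-\tau\E_\nu[\psi]
\leq\tau\E_U[\psi]+\frac{\tau^2}2-\tau\E_\nu[\psi]\leq-\frac{\tau^2}2.
\]
It starts at no more than $n$ and is never negative. So the learner returns
to Step~1 at most $2n/\tau^2$ times.

\smallskip\noindent\emph{Step 3: find a hypothesis.}
Now each tested function has expectations under $\nu$ and $U$ that differ
by at most $3\tau$. In particular, $\alpha/2\leq\nu(A)\leq2U(A)$. For every
$F$ of degree at most $d$,
\[
\E_\nu[F^2\one_A]\geq\Bigl(\frac{U(A)}{8N^4}-3\tau N^2\Bigr)\|F\|_A^2
\geq\frac{U(A)}{16N^4}\,\|F\|_A^2.
\]
Thus $\nu|A$ is $(d,32N^4)$-regular on $A$. By Theorem~\ref{thm:corr}, some
$F$ of degree at most $J$ has $\|F\|_A\leq1$ and
$\E_\nu[fF\one_A]\geq\alpha\gamma/2$.

Apply Lemma~\ref{lem:index}(ii) with $R=A$ again, now in degree $J$. This
gives at most $N_J$ polynomials $\chi_i$, known to the learner, with
$\|\chi_i\|_A\leq1$. On $A$, the polynomial $F$ is a combination of them
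with coefficients in $[-1,1]$. Hence one of the functions $\pm\chi_i$
satisfies $\E_\nu[\pm f\chi_i\one_A]\geq\beta$.

Applying Lemma~\ref{lem:round} to each $\pm\chi_i$ produces
$O(N_J/\beta)$ hypotheses, one of which has correlation at least $\beta/2$
with $f$. The learner estimates all their correlations with tolerance
$\beta/8$ and outputs the best. Its correlation with $f$ is at least
$\beta/4$.
\end{proof}

\subsection*{Running time.}
Theorems~\ref{thm:advice} and~\ref{thm:weight} use a common algorithm. It
takes a list of disjoint sets $C_1,\dots,C_t\subseteq X$, which we call
\emph{cells}. It also takes the parameters $d,J,\gamma$ of
Theorem~\ref{thm:corr} and a number $\beta>0$.

The algorithm draws a sample $S$ of size $M$, with empirical distribution
$\hat D$. It runs Lemma~\ref{lem:boost} on $\hat D$ with accuracy $\eps/2$
and correlation $\beta/2$. The weak learner receives an explicit rational
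distribution $\nu\leq(8/\eps)\hat D$. For each cell $C$ with $\nu(C)>0$, it
does the following.
\begin{enumerate}
\item Apply Theorem~\ref{thm:outlier} to $\nu$ and $C\cap S$, obtaining
polynomials $F_j$ and a set $A\subseteq C\cap S$.
\item By linear programming, maximize $\E_\nu[fF\one_A]$ over polynomials
$F$ of degree at most $J$ with $\|F\|_A\leq1$.
\item Form the hypotheses of Lemma~\ref{lem:round}. In their definition,
replace $A$ by $\{x\in C:|F_j(x)|\leq1\text{ for all }j\}$, which agrees
with $A$ on the sample.
\end{enumerate}
It returns the hypothesis most correlated with $f$ under $\nu$. By
Theorem~\ref{thm:corr} and Lemma~\ref{lem:round}, the correlation is at
least $\beta/2$ provided that
\begin{equation}\label{eq:need}
\text{for some cell, $f$ is balanced on $A$ and }\nu(A)\geq\beta/\gamma.
\end{equation}
Here ``balanced'' refers to the parameter for which $d,J,\gamma$ were
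chosen.

Each weak hypothesis is specified by a cell, a sign, and $O(N_J^2)$ sets of
the form $\{F\geq0\}$ with $\deg F\leq J$. So it comes from a fixed family
of size $t\cdot2^{O(nN_J^3)}$. The final hypothesis is determined by
$O(1/(\beta\eps)^2)$ weak ones. By Hoeffding's inequality and the union
bound, some $M=\poly(N_J,t,1/\beta,1/\eps)$ ensures the following with
probability $0.9$: every possible final hypothesis has true error within
$\eps/2$ of its empirical error.

Therefore, if~\eqref{eq:need} holds in every call, the algorithm learns $f$
to error $\eps$. Its running time is polynomial in $M$, $N_J$, $t$,
$1/\beta$, $1/\eps$, and the time needed to test membership in a cell.

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Let $f=\Phi(\sign p,\sign q)$ with $1\leq|p|\leq W$ on $X$. Then $f$ is
$(\log W)$-balanced on every nonempty set $A$: take $P=p$, $Q=q$, and let
$x_0$ maximize $|q|$ on $A$. Use the single cell $X$, the parameters of
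Theorem~\ref{thm:corr} for $L=\log W$, and $\beta=\gamma/2$.
Since $\nu(A)\geq1/2$, condition~\eqref{eq:need} always holds. The running
time is $n^{O(\Delta(\log W))}\poly(1/\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:advice}]
Put
\[
L=\Bigl\lceil\frac{(n\log(1/\eps))^{2/3}}{\log^{1/3}n}\Bigr\rceil,
\qquad\eta=\frac{\eps}{128},\qquad\alpha=\frac{\eps\eta^r}{32},
\]
with $r$ as in Lemma~\ref{lem:stable}. Construct the cells one at a time.
Let $Y$ be the set of points not yet covered. While $D(Y)>\eps/32$, use
Lemma~\ref{lem:stable} to choose a new cell $C\subseteq Y$ that is
$(L,\eta)$-stable for $D$. Every cell has $D(C)\geq\alpha$, so
$t\leq1/\alpha$.

The advice is the list of slabs that define the cells. On $X$, a slab is an
intersection of two halfspaces, so it can be written with $\poly(n)$ bits.
Take $d,J,\gamma$ from Theorem~\ref{thm:corr} with parameter
$L'=3L+\log(2n+2)$, and put $\beta=\alpha\gamma/4$.

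There are at most $2^{2(n+1)^2}$ slabs. Enlarging $M$ by
$\poly(n,1/\alpha,1/\eps)$, we may assume the following with probability
$0.9$. The distributions $\hat D$ and $D$ differ by at most
$\eps\alpha/128$ on the final uncovered set $Y$, and on $C\cap\Sigma$ for
every cell $C$ and every slab $\Sigma$.

We verify~\eqref{eq:need} for an arbitrary $\nu\leq(8/\eps)\hat D$. Since
$\hat D(Y)\leq\eps/16$, we have $\nu(Y)\leq1/2$. Thus
\[
\sum_i\nu(C_i)\geq\frac12\geq\frac12\sum_iD(C_i),
\]
and some cell $C$ has $\nu(C)\geq D(C)/2$. The corresponding set $A$ has
\[
\nu(A)\geq D(C)/4\geq\beta/\gamma.
\]
Suppose two slabs cover $A$. One of them, $\Sigma$, has
$\nu(C\cap\Sigma)\geq D(C)/8$. Then
$\hat D(C\cap\Sigma)\geq\eps D(C)/64$, and so
\[
D(C\cap\Sigma)\geq\frac{\eps D(C)}{64}-\frac{\eps\alpha}{128}\geq\eta D(C).
\]
Stability gives $\delta(C\cap\Sigma)\geq2^{-L}\delta(C)$. By
Theorem~\ref{thm:margin}, $f$ is $L'$-balanced on $A$, which
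proves~\eqref{eq:need}.

Finally, $r\log(1/\eta)$ and $\Delta(L')\log n$ are both
$O((n\log(1/\eps))^{1/3}\log^{4/3}n)$. This gives the stated bounds on the
running time and the advice.
\end{proof}

\begin{remark}
The advice in Theorem~\ref{thm:advice} serves only to describe stable sets.
Computing it requires a search for slabs that are heavy and lower $\delta$
substantially. We do not know how to carry out this search in time
$2^{\tilde O(n^{1/3})}$. It is the one obstacle, in our approach, to a
distribution-free algorithm with that running time.
\end{remark}

\end{document}
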